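\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\Id}{\mathrm{Id}}

\title[Thin obstacle problems with concave obstacles]{On the free boundary for thin obstacle problems with concave obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension, the thin obstacle problem with a concave obstacle has no singular free boundary points, both in the whole space and in uniformly convex domains with zero boundary values. No strict concavity is needed: the obstacle may have flat faces and edges, and every free boundary point near which it is smooth is regular. In particular, for a smooth obstacle the contact set is diffeomorphic to a closed ball. In the whole space the same holds for the fractional Laplacian of order $s\le\frac12$.
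\end{abstract}

\maketitle

\section{Introduction}

This article concerns the global structure of the free boundary in lower dimensional obstacle problems. We fix $n\ge2$ and write points of $\R^{n+1}$ as $x=(x',y)\in\R^n\times\R$. For $E\subset\R^{n+1}$ we put
\[
E^+:=E\cap\{y>0\}\qquad\text{and}\qquad E':=E\cap\{y=0\}.
\]
We identify $\{y=0\}$ with $\R^n$, and $\nabla'$ denotes the gradient in $x'$. Open balls of $\R^{n+1}$ are written $B_r(x)$, or $B_r$ when $x=0$.

Let $s\in(0,\frac12]$ and $a:=1-2s\in[0,1)$. We minimize $\int_\Omega|y|^a|\nabla v|^2\,dx$ among the functions which are even in $y$, vanish on $\de\Omega$ (at infinity if $\Omega=\R^{n+1}$), and lie above $\varphi$ on $\Omega'$. The hypotheses are:
\begin{itemize}
\item[(H1)] either $\Omega=\R^{n+1}$; or $s=\frac12$ and $\Omega$ is a bounded smooth convex domain, symmetric with respect to $\{y=0\}$, whose boundary has positive principal curvatures;
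\item[(H2)] $\varphi:\R^n\to\R$ is concave, $\max\varphi>0$, and $\{\varphi\ge0\}$ is a compact subset of $\Omega'$.
\end{itemize}
The minimizer $u$ is continuous and is characterized by the boundary condition together with
\begin{equation}\label{e:pb}
\begin{cases}
u\ge\varphi&\text{on }\Omega',\\
\dive(|y|^a\nabla u)\le0&\text{in }\Omega,\\
\dive(|y|^a\nabla u)=0&\text{in }\Omega\setminus\Lambda,
\end{cases}
\qquad\qquad \Lambda:=\Omega'\cap\{u=\varphi\}.
\end{equation}
The \emph{free boundary} $\Gamma$ is the boundary in $\R^n$ of the \emph{contact set} $\Lambda$. For $s=\frac12$ this is the scalar Signorini problem. For $\Omega=\R^{n+1}$ it is the obstacle problem for $(-\Delta)^s$ in $\R^n$ \cite{CS}.

A point $z\in\Gamma$ near which $\varphi$ is smooth is \emph{regular} if
\[
\limsup_{r\downarrow0}\,r^{-1-s}\sup_{B_r'(z)}(u-\varphi)>0,
\]
that is, if its frequency is $1+s$. We call it \emph{singular} otherwise. Near a regular point $\Gamma$ is a smooth hypersurface of $\R^n$, analytic if $\varphi$ is analytic \cite{ACS,CSS,KPS,DS,JN,KRS}.

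Much less can be said about the other points. For the zero obstacle, Focardi and Spadaro \cite{FS} proved that $\Gamma$ is rectifiable with locally finite Minkowski content. Andreucci, Focardi and Spadaro \cite{AFS} extended this to Lipschitz coefficients, and proved rectifiability of the points of finite order for Sobolev coefficients. Smoothness cannot be expected in general. There are blow-ups whose frequency does not occur in two dimensions \cite{FrS}, and smooth obstacles can produce very large singular sets \cite{FR}. Singular points disappear for almost every member of a monotone family when $n+1\le4$ \cite{FT}.

For a given solution, the result closest to ours is due to Barrios, Figalli and Ros-Oton \cite{BFR}. If $\Delta\varphi\le0$ (if $\Delta\varphi<0$ in a bounded domain), then singular points have frequency $2$ and lie on $C^1$ manifolds. Their theorem does not say whether such points occur.

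It is therefore natural to ask which geometric conditions on the data force the \emph{whole} free boundary to be smooth. The classical candidate is concavity. For $n=1$ it implies that $\Lambda$ is an interval, a fact familiar from the theory of equilibrium measures \cite{ST}; see also \cite{L1,N}. For the classical obstacle problem in the plane, Lewy and Stampacchia \cite{LS} and Kinderlehrer \cite{K} proved that strictly concave analytic obstacles give analytic Jordan curves. These arguments are two-dimensional. For $n\ge2$ one has the explicit solutions of Hertz \cite{H} and the convexity theorem of \cite{ERW}, both of which concern quadratic data. We answer the question for all concave obstacles.

\begin{theorem}\label{t:main}
Let $u$ solve \eqref{e:pb} under the hypotheses \textup{(H1)} and \textup{(H2)}. Then $\Lambda$ is connected, and every point of $\Gamma$ near which $\varphi$ is smooth is regular.
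\end{theorem}

When the obstacle is smooth everywhere, the description is complete.

\begin{theorem}\label{t:ball}
Assume in addition that $\varphi\in C^\infty(\R^n)$. Then $\Lambda$ is a smooth compact domain diffeomorphic to the closed unit ball of $\R^n$, and
\[
u-\varphi=g\,\dist(\cdot,\Lambda)^{1+s}\quad\text{near }\Gamma,
\]
with $g$ smooth and positive. If $\varphi$ is analytic, so is $\Gamma$.
\end{theorem}

No sign stronger than $D^2\varphi\le0$ is assumed. In particular Theorem~\ref{t:main} applies on a flat face of the obstacle, where \eqref{e:pb} is locally the zero obstacle problem of \cite{FS}. There we also obtain the shape of $\Gamma$.

\begin{corollary}\label{c:face}
Assume \textup{(H1)} and \textup{(H2)}, and let $\varphi$ be affine on an open convex set $F\subset\Omega'$. Then $\Gamma\cap F$ is analytic, and each connected component of $F\setminus\Lambda$ is convex.
\end{corollary}

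One motivation comes from elasticity. For $n=2$, $s=\frac12$ and $\Omega=\R^3$, the set $\Lambda$ is the contact region of a frictionless rigid punch pressed into an isotropic elastic half-space. Thus a smooth convex punch touches along a smooth disc, and on each face of a pyramidal punch the contact line is analytic and does not bend outwards. A second motivation comes from Riesz gases, where regularity of all boundary points of the support of the equilibrium measure is a standing assumption (see \cite{PS}). Theorem~\ref{t:ball} verifies it for smooth convex confining fields and kernels $|x'|^{-b}$ with $n-1\le b<n$.

\subsection{Ideas of the proof and difficulties}
Frequency functions are local, and cannot tell whether a singular point is actually present. We use instead two global properties:
\begin{itemize}
\item[(a)] outside $\Lambda$, the Hessian $D^2u$ has at most one positive eigenvalue;
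\item[(b)] the horizontal gradient $\nabla'u$ takes only values which $\nabla\varphi$ takes on $\Lambda$.
\end{itemize}
Property (a) is propagated along a deformation from Hertz's solution by a minimum principle for minus the second eigenvalue. The computation is related to Lewy's theorem on harmonic gradients in $\R^3$ \cite{L2,GW} and to the constant rank method of Caffarelli and Friedman \cite{CF}. Property (b) follows from (a) by a degree count. It replaces the planar arguments for the gradient map in \cite{LS,K}.

At a singular point $u$ has a limiting Hessian. If this matrix is invertible, the gradient map covers too much and (b) is violated. The main difficulty is that for a merely concave obstacle it may have a large kernel, and the convergence to it has no power rate. We overcome this by comparing two rates. Since $\Lambda$ concentrates near a set of zero capacity, the small eigenvalues decay no faster than $|x|^{1/4}$. Since a quadratic form is even, the odd part of $u$ in $x'$ is affine up to $O(|x|^{5/2})$. Together these facts suffice to invert the gradient map.

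The restriction $s\le\frac12$ enters both the minimum principle and the capacity argument, and we do not treat $\frac12<s<1$. Nor do we address the classification and uniqueness of blow-ups for general data.

\section{Preliminaries on the thin obstacle problem}\label{s:prel}

Set $b:=n-2s$, $K(x):=|x|^{-b}$ and $L:=\Delta+\frac ay\de_y$. By a solution, or subsolution, in an open set we mean a weak one for $\dive(|y|^a\nabla\,\cdot)$. Even solutions are smooth and satisfy the usual interior estimates \cite[Section 2]{CSS}. The strong maximum principle and the local $L^2$--$L^\infty$ estimate hold for subsolutions \cite{FKS}.

We have $u>0$ in $\Omega$, hence $\Lambda\subset\{\varphi>0\}$. Moreover
\begin{equation}\label{e:pot}
u=K*\mu-h,
\end{equation}
where $\mu\ne0$ is a positive measure on $\Lambda$. Here $h=0$ if $\Omega=\R^{n+1}$, and $h$ is even and harmonic in $\Omega$ otherwise. The function $w:=-u_y/y$ satisfies
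\begin{equation}\label{e:w}
\Delta u=aw\ \text{ and }\ w>0\ \text{ in }\Omega^+,\qquad \liminf_{y\downarrow0}w(z,y)>0\ \text{ for all }z\in\Omega'.
\end{equation}
If $\Omega=\R^{n+1}$, this follows from $w=b\int|x-z|^{-b-2}d\mu(z)$. In that case differentiating $K$ twice also gives
\begin{equation}\label{e:lower}
D^2u+w\,\Id\ge0 .
\end{equation}
If $\Omega$ is bounded, let $G$ be its Green function with pole on $\Omega'$. By convexity and symmetry, $\de_yG$ has nonpositive upper limit at every point of $\de(\Omega^+)$. So $\de_yG<0$ and $u_y<0$ in $\Omega^+$, and Hopf's lemma gives the last part of \eqref{e:w}.

We write $(\Omega_j,\varphi_j)\to(\Omega,\varphi)$ if all these data satisfy (H1) and (H2), $\Omega_j\to\Omega$ smoothly (or $\Omega_j=\Omega=\R^{n+1}$), and $\varphi_j\to\varphi$ locally uniformly. By concavity $\varphi_j^+\to\varphi^+$ uniformly, so $u_j\to u$ uniformly by comparison. Therefore $\Lambda_j$ eventually lies in any given neighbourhood of $\Lambda$, and $u_j\to u$ smoothly away from $\Lambda$, up to $\de\Omega$.

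The following linear estimates are standard.

\begin{lemma}\label{l:lin}
Let $v\in C(\overline{B_1^+})$ solve $Lv=0$ in $B_1^+$, and put $f:=v(\cdot,0)$.
\begin{itemize}
\item[(i)] If $f$ is smooth and $k+l\le2$, then in $B_{1/2}^+$
\[
y^l|\nabla'^k\de_y^lv|+y^{-2s}|\nabla'^2(v-f)|\le C\big(\|v\|_\infty+\|f\|_{C^4}\big).
\]
Moreover $v=f-\frac{\sigma}{2s}y^{2s}-\frac{\Delta f}{2(1+a)}y^2+o(y^2)$, where $\sigma:=-\lim_{y\downarrow0}y^av_y$.
\item[(ii)] If $|v|\le1$ and $|f|\le|x'|^{2+s}$, then there is an affine function $\ell$ with
\[
|v-y^{2s}\ell(x')|\le C|x|^{2+s}\quad\text{in }B_{1/2}^+ .
\]
\end{itemize}
\end{lemma}

\begin{proof}
A solution with zero trace is $y^{2s}$ times a smooth even function, because the quotient is an even solution for the exponent $2-a$. So it suffices to consider the Poisson integral of a cut-off of $f$, whose kernel is $c\,y^{2s}(|x'-z|^2+y^2)^{-\frac n2-s}$ \cite{CS}.

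Part (i) follows from the expansion at the origin of the corresponding Bessel multiplier. For (ii), expand the kernel as $y^{2s}\big(k_0(z)+k_1(z)\cdot x'\big)$, with $|k_i|\le C|z|^{-n-2s-i}$. For $|z|>2|x|$ the error is at most $Cy^{2s}|x|^2|z|^{-n-2s-2}$, and its integral against $|z|^{2+s}$ is $O(|x|^{2+s})$. On $|z|<2|x|$, the kernel and the two terms of its expansion each contribute $O(|x|^{2+s})$.
\end{proof}

Next we recall the local theory of the free boundary.

\begin{theorem}[\cite{CSS,JN,KRS,AR}]\label{t:local}
Let $\varphi$ be smooth near $z\in\Lambda$. Near $z$, the trace of $u$ is $C^{1,s}$, the function $\nabla'u$ is continuous in $\R^{n+1}$, and $\nabla'u=\nabla\varphi$ on $\Lambda$.

If $z\in\Gamma$ is regular, then near $z$ the set $\Lambda$ is a smooth domain (analytic if $\varphi$ is), and $u-\varphi=g\,\dist(\cdot,\Lambda)^{1+s}$ with $g$ smooth and positive. If $z\in\Gamma$ is singular, then near $z$
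\begin{equation}\label{e:quad}
|u(x)-\varphi(z)-\nabla\varphi(z)\cdot(x'-z)|\le C|x-z|^2 .
\end{equation}
\end{theorem}

Estimate \eqref{e:quad} is the frequency gap and the growth estimate of \cite[Section 6]{CSS}. We also need the regularity statement to be stable.

\begin{proposition}\label{p:stab}
Let $(\Omega_j,\varphi_j)\to(\Omega,\varphi)$ with $\varphi_j\to\varphi$ in $C^\infty_{\rm loc}$, and let all points of $\Gamma$ be regular. Then for large $j$ all points of $\Gamma_j$ are regular, and $\Lambda_j\to\Lambda$ as smooth domains. Moreover, if $z\in\Gamma_j$ and $\nu$ is the outer normal of $\Lambda_j$ at $z$, then
\begin{equation}\label{e:exp}
\big|(u_j-\varphi_j)(x')-c_z\big((x'-z)\cdot\nu\big)_+^{1+s}\big|\le C|x'-z|^{2+s}\quad\text{in }B'_{r_0}(z),
\end{equation}
where $c\le c_z\le C$, and $c,C,r_0>0$ do not depend on $j$ and $z$.
\end{proposition}

\begin{proof}
Let $\chi\in C_c^\infty(\Omega';[0,1])$ equal $1$ near $\{\varphi\ge0\}$. The trace of $K*\mu_j$ solves the obstacle problem for $(-\Delta)^s$ in $\R^n$, with obstacle $\chi(\varphi_j+h_j)$ and contact set $\Lambda_j$. These obstacles converge smoothly. Hence the functions $v_j:=K*\mu_j-\chi(\varphi_j+h_j)$ are bounded in $C^{1,s}(\R^n)$ and uniformly semiconvex \cite{CSS}. In particular the pressures $\sigma_j=-\lim_{y\downarrow0}y^a\de_yu_j$ converge uniformly to $\sigma$.

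We have $\sigma>0$ in the interior of $\Lambda$. Otherwise the expansion in Lemma~\ref{l:lin}(i) and $\Delta\varphi\le0$ would contradict \eqref{e:w}. So compact subsets of the interior of $\Lambda$ eventually lie in $\Lambda_j$, and $\Gamma_j\to\Gamma$ in the Hausdorff distance.

Fix a small $r$. For large $j$ and $z\in\Gamma_j$, the rescaling $r^{-1-s}v_j(z+r\,\cdot)$ is almost convex, solves the obstacle problem with an almost constant right-hand side, and has size bounded below. By \cite[Theorem 2.2]{FRS}, $\Gamma_j\cap B'_{r/2}(z)$ is a $C^{1,\tau}$ graph, and \eqref{e:exp} holds with exponent $1+s+\tau$ in place of $2+s$, with uniform constants. Comparing with the limit at one small scale gives $c_z\ge c$.

The higher order boundary Harnack and boundary Schauder estimates of \cite{AR}, applied to the derivatives of $v_j$ as in \cite[Section 5]{AR}, now bound $\Gamma_j$ and $v_j/\dist(\cdot,\Lambda_j)^{1+s}$ in every $C^k$ norm, uniformly in $j$. The conclusions follow.
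\end{proof}

\section{The second eigenvalue of the Hessian}\label{s:eig}

In $\Omega\setminus\Lambda$ let $\lambda_1\ge\dots\ge\lambda_{n+1}$ be the eigenvalues of $D^2u$. We set
\[
m:=-\lambda_2,\qquad\qquad \beta:=\frac{6|D^3u|}{\lambda_1}\quad\text{where }\lambda_1>0 .
\]
Since $\Delta u\ge0$, we have $\lambda_1>0$ wherever $D^2u\ne0$. Recall that $\lambda_2\le-\kappa$ if and only if $D^2u\le-\kappa\,\Id$ on some hyperplane.

\subsection{The minimum principle}

\begin{lemma}\label{l:key}
Suppose that $\lambda_2\le0<\lambda_1$ at $x_0\in\Omega\setminus\Lambda$. There is a smooth function $\psi\le\lambda_2$ near $x_0$ with $\psi(x_0)=\lambda_2(x_0)$. If $x_0\notin\Omega'$, it can be chosen so that
\begin{equation}\label{e:key}
L\psi\ge-\beta|\nabla\psi|\quad\text{at }x_0.
\end{equation}
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_{n+1}$ be orthonormal eigenvectors of $D^2u(x_0)$. In this proof numerical subscripts denote derivatives in these fixed directions, and the $\lambda_i$ are evaluated at $x_0$. Let $c_3,\dots,c_{n+1}$ be affine functions vanishing at $x_0$. Define $\psi(x)$ as the least eigenvalue of $D^2u(x)$ restricted to the plane spanned by $e_1$ and $e_2+\sum_{i\ge3}c_i(x)e_i$.

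By the min-max principle $\psi$ lies below the second eigenvalue, with equality at $x_0$. It is smooth because $\lambda_1>\lambda_2$. Up to terms of third order in $x-x_0$,
\[
\psi=u_{22}+\sum_{i\ge3}\big(2c_iu_{2i}+(\lambda_i-\lambda_2)c_i^2\big)-\frac{u_{12}^2}{\lambda_1-\lambda_2}.
\]
Let $x_0\notin\Omega'$. At $x_0$ we get $\nabla\psi=\nabla u_{22}$ and, using $\lambda_2\le0$,
\begin{equation}\label{e:k1}
L\psi\ge Lu_{22}+\sum_{i\ge3}\big(4\nabla c_i\cdot\nabla u_{2i}-2|\lambda_i||\nabla c_i|^2\big)-\frac{2|\nabla u_{12}|^2}{\lambda_1}.
\end{equation}
The equation $\Delta u=aw$ gives
\begin{equation}\label{e:k2}
aw+\sum_{i\ge3}|\lambda_i|\le\lambda_1,\qquad\qquad \sum_{i\ge3}u_{2ii}-aw_2=-u_{112}-u_{222}.
\end{equation}

If $a=0$ then $Lu_{22}=0$. If $a>0$, put $\gamma:=(e_2\cdot\nabla y)/y$. Differentiating $yw=-u_y$ once and twice along $e_2$, we find at $x_0$
\[
w_2=-\gamma(\lambda_2+w),\qquad\qquad Lu_{22}=-2a\gamma w_2=2a\gamma^2(\lambda_2+w).
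\]
By \eqref{e:lower} we have $0\le\lambda_2+w\le w$. So in both cases, for every $k\in\R$,
\begin{equation}\label{e:k3}
Lu_{22}\ge\frac{2aw_2^2}{w}\ge-4akw_2-2awk^2 .
\end{equation}

Choose $\nabla c_i=\lambda_1^{-1}u_{12i}\,e_1+k\,e_i$. Since $|\lambda_i|\le\lambda_1$, the $i$-th term of the sum in \eqref{e:k1} is at least
\[
2\lambda_1^{-1}u_{12i}^2+4ku_{2ii}-2|\lambda_i|k^2.
\]
The first summand cancels the corresponding part of $2|\nabla u_{12}|^2/\lambda_1$. By \eqref{e:k2} and \eqref{e:k3},
\[
L\psi\ge-4k(u_{112}+u_{222})-2\lambda_1k^2-\frac{2(u_{112}^2+u_{122}^2)}{\lambda_1}.
\]
For $k=-u_{112}/\lambda_1$ the right-hand side equals $(4u_{112}u_{222}-2u_{122}^2)/\lambda_1$. Since $u_{222}=\psi_2$ and $u_{122}=\psi_1$, this proves \eqref{e:key}.
\end{proof}

\begin{corollary}\label{c:comp}
Let $V\subset\subset\Omega\setminus\Lambda$ be open, with $\lambda_2\le0<\lambda_1$ on $\overline V$.
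\begin{itemize}
\item[(i)] Let $\Theta\in C^2(\overline V)$ satisfy $L\Theta\ge\beta|\nabla\Theta|+c$ in $V\setminus V'$ for some $c>0$. Then $m-\Theta$ attains its minimum on $\de V$.
\item[(ii)] The function $m$ attains its minimum on $\de V$.
\item[(iii)] If $V\subset\subset\Omega^+$ is connected, then either $m>0$ or $m\equiv0$ in $V$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) Suppose that $m-\Theta-\eps|y|$ has a minimum at $x_0\in V$, and let $\psi$ be as in Lemma~\ref{l:key}. Then $\psi+\Theta+\eps|y|$ has a local maximum at $x_0$. The corner of $|y|$ excludes $x_0\in V'$. Since $L|y|\ge0$, at $x_0$ we get $|\nabla\psi|\le|\nabla\Theta|+\eps$ and
\[
L\psi\le-\beta|\nabla\Theta|-c .
\]
This contradicts \eqref{e:key} if $\eps\sup_V\beta<c$. Now let $\eps\downarrow0$.

(ii) Apply (i) to $\Theta=\eps e^{Mx_1}$ with $M$ large, and let $\eps\downarrow0$.

(iii) Otherwise there is a ball $B_R(p)\subset\subset V$ in which $m>0$, with $m(x_0)=0$ at a boundary point $x_0$. Apply (i) in $B_R(p)\setminus\overline{B_{R/2}}(p)$ with $\Theta=\eps(e^{-M|x-p|^2}-e^{-MR^2})$. It shows that $m$ grows linearly from $x_0$ into the ball. However $\psi\le\lambda_2\le0=\psi(x_0)$ forces $\nabla\psi(x_0)=0$. Thus $m\le-\psi=o(|x-x_0|)$, a contradiction.
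\end{proof}

\subsection{Boundary values}
We first consider the outer boundary.

\begin{lemma}\label{l:outer}
Let $(\Omega_j,\varphi_j)\to(\Omega,\varphi)$. There is an open set $Q$ with $\Lambda\subset Q\subset\subset\Omega$ such that $m>0$ in $\Omega\setminus Q$, and $m_j>0$ in $\Omega_j\setminus Q$ for large $j$.
\end{lemma}

\begin{proof}
If $\Omega=\R^{n+1}$, then $D^2u_j=\mu_j(\R^n)\big(D^2K+O(|x|^{-b-3})\big)$ at infinity, uniformly in $j$, and the same holds for $u$. Since $D^2K=-b|x|^{-b-2}\Id$ on $x^\perp$, a large ball will do.

If $\Omega$ is bounded, the restriction of $D^2u$ to a tangent plane of $\de\Omega$ is $-|\nabla u|$ times the second fundamental form. This is negative definite by (H1) and Hopf's lemma. We conclude by the smooth convergence near $\de\Omega$.
\end{proof}

Near a regular contact set the obstacle provides the negative directions.

\begin{proposition}\label{p:edge}
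In the setting of Proposition~\ref{p:stab}, assume that $D^2\varphi\le-\kappa\,\Id$ on $\Lambda$, with $\kappa>0$. If $x_j\in\Omega_j\setminus\Lambda_j$ converge to a point of $\Lambda$, then
\[
\liminf_j m_j(x_j)\ge\kappa .
\]
\end{proposition}

\begin{proof}
If the limit is interior to $\Lambda$, then $\nabla'^2u_j(x_j)$ converges to $D^2\varphi$ by Lemma~\ref{l:lin}(i), and we use the horizontal hyperplane.

Suppose that the limit is on $\Gamma$. For each $j$, put the origin at a point of $\Gamma_j$ nearest to $x_j'$, and let the outer normal there point along the $x_n$-axis. By symmetry we may assume $x_j=(0,\dots,0,x_n,y)$ with $y\ge0$. Set
\[
r:=\sqrt{x_n^2+y^2},\qquad \varrho:=r+x_n,\qquad W:=\varrho^s(x_n-sr).
\]
Direct differentiation gives
\[
W_{x_n}=(1-s^2)\varrho^s,\qquad W_y=-s(1+s)\,y\,\varrho^{s-1}.
\]
Thus $W$ is an even solution outside $\{y=0,\ x_n\le0\}$, and its trace is $2^s(1-s)(x_n)_+^{1+s}$. For vectors $\eta=(\eta',\eta_y)$ in the hyperplane $(\nabla\varrho)^\perp$, the same formulas give
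\begin{equation}\label{e:W}
D^2W(\eta,\eta)=-s(1+s)\varrho^{s-1}\eta_y^2\le-c\,r^{s-1}\eta_y^2,\qquad\qquad \eta_y^2\le\frac{\varrho}{2r}|\eta|^2 .
\end{equation}

Let $P$ be the second order Taylor polynomial of $\varphi_j$ at $0$, minus $\frac{\Delta\varphi_j(0)}{2(1+a)}y^2$. Then $LP=0$. By \eqref{e:exp} there is $\gamma_j\in[c,C]$ such that the trace of
\[
E:=u_j-P-\gamma_jW
\]
is $O(|x'|^{2+s})$. Lemma~\ref{l:lin}(ii) gives $E=|y|^{2s}\ell(x')+O(|x|^{2+s})$, with $\ell$ affine.

Near the origin, $E$ is an even solution across the cone $\{y=0,\ x_n>|x'|/2\}$. If $\ell\ne0$, blowing up $E$ would show that $|y|^{2s}$ times the lowest order term of $\ell$ is a solution across this cone, which is false. Hence $|E|\le C|x|^{2+s}$, uniformly in $j$.

We now work at $x_j$, where $r=|x_j|\to0$. If $y\ge r/10$ or $x_n>0$, interior estimates for even solutions give $|D^2E|\le Cr^s$. Otherwise, on $B'_{r/2}(x_j')$ the trace of $E$ is the Taylor remainder of $\varphi_j$. After rescaling, Lemma~\ref{l:lin}(i) gives
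\[
|D^2E(\eta,\eta)|\le Cr^s\Big(|\eta'|+\frac ry|\eta_y|\Big)^2 .
\]
In this case $\varrho=y^2/(r-x_n)\le y^2/r$. So by \eqref{e:W} the right-hand side is at most $Cr^s|\eta|^2$ on $(\nabla\varrho)^\perp$. In all cases, on this hyperplane,
\[
D^2u_j(\eta,\eta)\le-\kappa|\eta'|^2+(C-c\,r^{s-1})\eta_y^2+o(1)|\eta|^2\le(-\kappa+o(1))|\eta|^2 .\qedhere
\]
\end{proof}

\section{The gradient map}\label{s:grad}

\begin{definition}
Data $(\Omega,\varphi)$ satisfying (H1) and (H2) are \emph{good} if:
\begin{itemize}
\item $\varphi$ is smooth and $D^2\varphi<0$ on $\R^n$;
\item all points of $\Gamma$ are regular, and $\Lambda$ is diffeomorphic to a closed ball;
\item $m>0$ in $\Omega\setminus\Lambda$.
\end{itemize}
\end{definition}

\begin{lemma}\label{l:incl}
For good data, $\nabla'u(\Omega^+)\subset\nabla\varphi(\Lambda)$.
\end{lemma}

\begin{proof}
In $\Omega\setminus\Lambda$ the Hessian has one positive and $n$ negative eigenvalues. Hence $\nabla u$ is a local diffeomorphism there, and its Jacobian has sign $(-1)^n$.

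Suppose that it takes a value $(p,q)$ with $p\notin\nabla\varphi(\Lambda)$. Such values form an open set. So we may assume that $(p,q)\ne0$ and, if $\Omega$ is bounded, that $(p,q)\notin\nabla u(\de\Omega)$. Let $U:=\Omega$ if $\Omega$ is bounded. Otherwise let $U$ be a large ball, containing $\Lambda$, outside which $|\nabla u|<|(p,q)|$.

By Theorem~\ref{t:local}, $\nabla'u\ne p$ in a neighbourhood $N\subset\subset U$ of $\Lambda$. Let $\chi$ be continuous, with $\chi=0$ near $\Lambda$ and $\chi=1$ outside $N$. The map
\[
\Phi:=(\nabla'u-p,\ \chi u_y-q)
\]
is continuous on $\overline U$, and its zeros are exactly the solutions of $\nabla u=(p,q)$. Therefore its degree is $(-1)^nk$ for some $k\ge1$.

On $\de U$ we have $\Phi=\nabla u-(p,q)$. If $\Omega=\R^{n+1}$, the degree is therefore $0$. If $\Omega$ is bounded, then $\nabla u=-|\nabla u|\,\nu$ on $\de\Omega$, where the Gauss map $\nu$ is a diffeomorphism onto the sphere. So $\nabla u$ parametrizes the boundary of a star-shaped set, and the degree is $0$ or $(-1)^{n+1}$. Each case is a contradiction.
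\end{proof}

\begin{lemma}\label{l:limit}
Let $(\Omega,\varphi)$ be a limit of good data. Then $m\ge0$ in $\Omega\setminus\Lambda$, and $m>0$ in $\Omega^+\cap\{D^2u\ne0\}$.
\end{lemma}

\begin{proof}
The first claim follows from smooth convergence. The set $\Omega^+\cap\{D^2u\neq0\}$ is connected. For $a>0$ it equals $\Omega^+$ by \eqref{e:w}. For $a=0$ its complement in $\Omega^+$ lies in the critical set of the nonconstant harmonic function $u_y$, which is an analytic set of codimension at least two. By Lemma~\ref{l:outer}, $m$ is positive at some of its points. Corollary~\ref{c:comp}(iii) concludes the proof.
\end{proof}

\section{Absence of singular points}\label{s:sing}

This section contains the main step. The limit obstacle is only assumed to be concave.

\begin{proposition}\label{p:nosing}
Let $(\Omega_j,\varphi_j)\to(\Omega,\varphi)$, where the data $(\Omega_j,\varphi_j)$ are good. Then every point of $\Gamma$ near which $\varphi$ is smooth is regular.
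\end{proposition}

We argue by contradiction. Throughout the section $0\in\Gamma$ is singular, $\varphi$ is smooth near $0$, and
\[
p_0:=\nabla\varphi(0),\qquad \ell_0(x):=\varphi(0)+p_0\cdot x',\qquad x^t:=(0,t)\in\Omega^+ .
\]

\subsection{The limiting Hessian}

\begin{lemma}\label{l:H0}
There is a symmetric matrix $H_0\ne0$ such that, for every $\delta>0$,
\begin{equation}\label{e:H0}
D^2u(x)\to H_0\ \text{ and }\ |x||D^3u(x)|\to0\qquad\text{as }x\to0\text{ with }\dist(x,\Lambda)\ge\delta|x|.
\end{equation}
Moreover, after a rotation of $\R^n$, we have $|x_n|=o(|x|)$ as $x\to0$ in $\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{e:quad} and interior estimates, $w(x^t)$ is bounded as $t\downarrow0$. Since $h_y/y$ is bounded, \eqref{e:pot} and monotone convergence give
\begin{equation}\label{e:int}
\int|z|^{-b-2}\,d\mu(z)<\infty,\qquad\text{hence}\qquad \mu(B_r)=o(r^{b+2}).
\end{equation}
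Put $H_0:=\int D^2K(z)\,d\mu(z)-D^2h(0)$. Write $u=u_r+u^r$, where $u_r\ge0$ is the potential of the restriction of $\mu$ to $B_{2r}$.

By \eqref{e:int} and dominated convergence, $D^2u^r=H_0+o(1)$ and $r|D^3u^r|=o(1)$ in $B_r$. At distance at least $\delta r$ from $\Lambda$ we have $|D^ku_r|=o(r^{2-k})$. This proves \eqref{e:H0}.

Again by \eqref{e:int}, $u^r(0)$ and $\nabla u^r(0)$ differ from their limits as $r\downarrow0$ by $o(r^2)$ and $o(r)$, respectively. The limiting affine function takes the value $u(0)$ at the origin. Since $u^r\le u\le\ell_0+C|x|^2$, it must be $\ell_0$. Hence
\begin{equation}\label{e:out}
u^r=\ell_0+\tfrac12H_0(x,x)+o(r^2)\quad\text{in }B_r .
\end{equation}

The matrix $H_0$ is block diagonal, with blocks $H'$ and $-w_0$, where $w_0=\lim_{t\downarrow0}w(x^t)$. By \eqref{e:w}, $w_0>0$ and $\operatorname{tr}H'=(1+a)w_0$. So $A:=H'-D^2\varphi(0)$ has positive trace.

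As $b<n$, the mean of $u_r$ over $B_r'$ is at most $Cr^{-b}\mu(B_{2r})=o(r^2)$. Thus $r^{-2}(u-\varphi)(r\,\cdot)\to\frac12A(x',x')$ in $L^1(B_1')$, and $A\ge0$. On $\Lambda$ we have $u^r\le\varphi$, so \eqref{e:out} gives $A(x',x')\le o(|x'|^2)$. It remains to take the $x_n$-axis along an eigenvector of $A$ with positive eigenvalue.
\end{proof}

From now on $\rho:=\sqrt{x_n^2+y^2}$. Near the origin $\Lambda$ lies in arbitrarily thin cones around the plane $\{\rho=0\}$, which has codimension two.

\subsection{Slow decay of the second eigenvalue}

\begin{lemma}\label{l:slow}
There is $c>0$ such that $\lambda_1\ge c$ and $m\ge c\,t^{1/4}$ in $\overline{B_{t/2}}(x^t)$ for all small $t$.
\end{lemma}

\begin{proof}
The bound on $\lambda_1$ follows from \eqref{e:H0}, because $H_0\ne0$ has nonnegative trace. Put
\[
\delta:=\frac1{32(n+2)},\qquad \mathcal C:=\{\rho>\delta^8|x|\},\qquad \Theta_0:=|x|^{1/8}\rho^{1/8}-\delta|x|^{1/4}.
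\]
Then $\Theta_0$ vanishes on $\de\mathcal C$. We use the identity
\[
L\big(|x|^\alpha\rho^\eta\big)=|x|^\alpha\rho^\eta\Big(\frac{\alpha(\alpha+2\eta+n-1+a)}{|x|^2}+\frac{\eta(\eta+a)}{\rho^2}\Big).
\]
Since $a\ge0$ and $\rho\le|x|$, it gives
\[
L\Theta_0\ge\Big(\frac1{64}-\frac{\delta(n+2)}4\Big)|x|^{-7/4}=\frac1{128}|x|^{-7/4}.
\]
For a small $r_0$, set
\[
\Theta:=\Theta_0+2r_0^{-7/4}\big((n+1)y^2-|x|^2\big).
\]
The added term is a subsolution. In $\mathcal C\cap B_{r_0}$ we have $|\nabla\Theta|\le C|x|^{-3/4}$, with $C$ independent of $r_0$. By Lemma~\ref{l:H0}, if $r_0$ is small then $\overline{\mathcal C\cap B_{r_0}}$ meets $\Lambda$ only at $0$. Moreover, on this set $\lambda_1\ge c$ and $\beta=o(1/|x|)$. So we can fix $r_0$ such that
\[
L\Theta\ge\beta|\nabla\Theta|+\tfrac1{256}r_0^{-7/4}\qquad\text{in }\mathcal C\cap B_{r_0}\cap\{y\ne0\}.
\]

We have $\Theta\le0$ on $\de\mathcal C$, and also on the part of $\de B_{r_0}$ where $2(n+1)y^2\le r_0^2$. On the rest of $\de B_{r_0}\cap\overline{\mathcal C}$, the function $m$ has a positive lower bound by Lemma~\ref{l:limit}. Since $m\ge0$ everywhere, there is $\eps>0$ with $m\ge\eps\Theta$ on $\de(\mathcal C\cap B_{r_0})\setminus\{0\}$. On $\mathcal C\cap\de B_r$ we have $m-\eps\Theta\ge-Cr^{1/4}$.

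Apply Corollary~\ref{c:comp}(i) in $\mathcal C\cap B_{r_0}\setminus\overline{B_r}$ and let $r\downarrow0$. This gives $m\ge\eps\Theta$ in $\mathcal C\cap B_{r_0}$. In $\overline{B_{t/2}}(x^t)$ we have $\rho\ge|x|/3$, so $\Theta\ge ct^{1/4}-Ct^2$ there.
\end{proof}

\subsection{Fast decay of the odd part}

\begin{lemma}\label{l:odd}
For small $t$ we have $|\nabla'u(x^t)-p_0|\le Ct^{3/2}$.
\end{lemma}

\begin{proof}
Set
\[
v(x',y):=u(x',y)-u(-x',y)-2p_0\cdot x',\qquad S(r):=\sup_{B_r}|v| .
\]
Since $\nabla'v(x^t)=2(\nabla'u(x^t)-p_0)$, by interior estimates it suffices to prove that $S(r)\le Cr^{5/2}$.

At points of $\Lambda$ near $0$,
\[
v\le\varphi(x')-\varphi(-x')-2p_0\cdot x'\le C_0|x'|^3 .
\]
Outside $\Lambda$, the function $v$ is a subsolution by \eqref{e:pb}. Hence $(v-8C_0r^3)_+$ is a subsolution in $B_{2r}$. As $v$ is odd in $x'$, the local maximum estimate yields
\begin{equation}\label{e:sub}
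S(r)\le C\Big(\int_{B_2}|y|^a\,v(rx)^2\,dx\Big)^{1/2}+Cr^3 .
\end{equation}

Suppose that $S(r)/r^{5/2}$ is unbounded on a small interval $(0,r_0]$. By \eqref{e:quad} we have $S(r)\le Cr^2$. So the quotient $S(r)/(r^{5/2}+r^{3/2}/k)$ attains its maximum $M_k$ at some $r_k\in(0,r_0]$. We have $M_k\to\infty$, whence $r_k\to0$ and $r_k^3/S(r_k)\to0$. The functions $v_k:=v(r_k\,\cdot)/S(r_k)$ satisfy
\[
\sup_{B_1}|v_k|=1,\qquad\qquad \sup_{B_R}|v_k|\le\max\{R^{3/2},R^{5/2}\}\quad\text{for }0<R\le r_0/r_k .
\]

The function $v$ is a solution outside $\Lambda\cup(-\Lambda)$. By Lemma~\ref{l:H0}, a subsequence of $(v_k)$ converges locally uniformly in $\{\rho>0\}$ to a locally bounded solution $v_\infty$. The plane $\{\rho=0\}$ has zero capacity because $a\ge0$, so $v_\infty$ extends to an even solution in $\R^{n+1}$.

By the growth bounds and interior estimates, $v_\infty$ is a homogeneous polynomial of degree two. Being even in $y$ and odd in $x'$, it vanishes. By dominated convergence, \eqref{e:sub} now gives $\sup_{B_1}|v_k|\to0$, a contradiction.
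\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:nosing}]
Since $0\in\de\Lambda$ and $u_j\to u$, there are points $z_j\to0$ in $\R^n\setminus\Lambda_j$. The $\varphi_j$ are concave and $\varphi$ is differentiable at $0$, so $p_j:=\nabla\varphi_j(z_j)\to p_0$. As $\nabla\varphi_j$ is injective, $p_j\notin\nabla\varphi_j(\Lambda_j)$. Lemma~\ref{l:incl} then shows that
\begin{equation}\label{e:omit}
\nabla'u_j\ne p_j\quad\text{in }\Omega_j^+ .
\end{equation}

By Lemma~\ref{l:slow}, for each small $t$ and all $j$ large depending on $t$,
\[
\|(D^2u_j)^{-1}\|\le Ct^{-1/4}\quad\text{in }\overline{B_{t/2}}(x^t),
\]
with $C$ independent of $t$. Lifting segments through the local diffeomorphism $\nabla u_j$, we see that the image of this ball contains the ball of radius $ct^{5/4}$ centred at $\nabla u_j(x^t)$.

By Lemma~\ref{l:odd} we can fix $t$ so small that $|\nabla'u(x^t)-p_0|<\frac c2t^{5/4}$. For large $j$ the image then contains $(p_j,\de_yu_j(x^t))$, which contradicts \eqref{e:omit}.
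\end{proof}

\section{The structure of the free boundary}\label{s:struct}

We first show that there are enough good data.

\begin{proposition}\label{p:good}
If $(\Omega,\varphi)$ satisfies \textup{(H1)} and \textup{(H2)}, $\varphi$ is smooth and $D^2\varphi<0$, then $(\Omega,\varphi)$ is good.
\end{proposition}

\begin{proof}
After a translation, $\varphi(0)>0$. By Appendix~\ref{a:hertz} there are good data $(\Omega_0,\varphi_0)$ with $\varphi_0(0)>0$, $\{\varphi_0\ge0\}\subset\{\varphi>0\}$ and $\Omega_0\supset\Omega$. For $\tau\in[0,1]$ put
\[
\varphi_\tau:=(1-\tau)\varphi_0+\tau\varphi,\qquad\qquad \Omega_\tau:=(1-\tau)\Omega_0+\tau\Omega .
\]
These data satisfy (H1) and (H2) and depend smoothly on $\tau$. There is $\kappa>0$ such that $D^2\varphi_\tau\le-\kappa\,\Id$ on $\{\varphi\ge0\}\supset\Lambda_\tau$ for all $\tau$. We show that the set of good parameters is open and closed. Let $\tau_j\to\tau$, and let $Q$ be as in Lemma~\ref{l:outer}.

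Suppose that $\tau$ is good. By Proposition~\ref{p:stab}, for large $j$ the set $\Gamma_{\tau_j}$ is regular and $\Lambda_{\tau_j}$ is diffeomorphic to $\Lambda_\tau$. If $m_{\tau_j}(x_j)\le0$ along a subsequence, then $x_j\in Q$, and we may assume that $x_j$ converges. A limit outside $\Lambda_\tau$ contradicts $m_\tau>0$. A limit in $\Lambda_\tau$ contradicts Proposition~\ref{p:edge}. So $\tau_j$ is good for large $j$.

Suppose that all the $\tau_j$ are good. Proposition~\ref{p:edge}, applied to a constant sequence, and Corollary~\ref{c:comp}(ii) give
\[
m_{\tau_j}\ge\min\Big\{\kappa,\ \min_{\de Q}m_{\tau_j}\Big\}\quad\text{in }Q\setminus\Lambda_{\tau_j}.
\]
The right-hand side has a positive limit, so $m_\tau>0$ in $\Omega_\tau\setminus\Lambda_\tau$. By Proposition~\ref{p:nosing} all points of $\Gamma_\tau$ are regular. By Proposition~\ref{p:stab}, $\Lambda_\tau$ is diffeomorphic to a ball. So $\tau$ is good.
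\end{proof}

\subsection*{Proof of Theorems~\ref{t:main} and \ref{t:ball}}
Let $\varphi_j$ be a mollification of $\varphi$ at scale $1/j$, minus $|x'|^2/j$. For large $j$ the data $(\Omega,\varphi_j)$ are good by Proposition~\ref{p:good}, and they converge to $(\Omega,\varphi)$. Proposition~\ref{p:nosing} gives the regularity statement in Theorem~\ref{t:main}.

If $\varphi$ is smooth, then $\varphi_j\to\varphi$ in $C^\infty_{\rm loc}$. Theorem~\ref{t:ball} follows from Proposition~\ref{p:stab} and Theorem~\ref{t:local}.

It remains to show that $\Lambda$ is connected for a general $\varphi$. Suppose that it is the disjoint union of two nonempty compact sets $\Lambda^1$ and $\Lambda^2$, with disjoint compact neighbourhoods $N^1$ and $N^2$. Fix a small $t>0$, and let $u^t$ be the solution with obstacle $\varphi+t$. For large $j$ the contact set of $\varphi_j+t$ is connected and lies in $N^1\cup N^2$. Along a subsequence it lies, say, in $N^1$. Thus $u^t$ is a solution in $\Omega\setminus N^1$, and $u^t-u$ is a subsolution there.

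By comparison $u^t-u\le t$, and equality holds on $\Lambda^2$. By the strong maximum principle $u^t-u\equiv t$ in $\Omega^+$, which contradicts the boundary condition. \qed

\subsection*{Proof of Corollary~\ref{c:face}}
Analyticity follows from Theorems~\ref{t:main} and \ref{t:local}. Fix $z\in\Gamma\cap F$, with outer normal $\nu$ and a unit tangent vector $e$. Near $z$ write $v:=u-\varphi=g\,d^{1+s}$, where $d$ is the signed distance from $\Gamma$, positive outside $\Lambda$. At $z+t\nu$, as $t\downarrow0$,
\[
v_{\nu\nu}\ge c\,t^{s-1},\qquad v_{\nu e}=O(t^s),\qquad v_{ee}=(1+s)g(z)\,d_{ee}(z)\,t^s+O(t^{1+s}).
\]
Since $\varphi$ is affine, Lemma~\ref{l:limit} shows that $D^2v$ is not positive definite on the plane spanned by $\nu$ and $e$. Hence $v_{ee}\le v_{\nu e}^2/v_{\nu\nu}=O(t^{1+s})$, and $d_{ee}(z)\le0$.

Thus each component of $F\setminus\Lambda$ has a local supporting hyperplane at each of its boundary points. It is convex by Tietze's theorem \cite{V}. \qed

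\appendix

\section{Hertz's solution}\label{a:hertz}

The starting point of the deformation is the classical potential of a flattened ellipsoid (cf.\ \cite{H} for $n=2$, $s=\frac12$). Set
\[
q(x,t):=1-\frac{|x'|^2}{1+t}-\frac{y^2}{t},\qquad\qquad \omega(t):=(1+t)^{-n/2}\,t^{s-1}.
\]
For $x\notin\overline{B_1'}$ let $\zeta(x)$ be the unique positive root of $q(x,\cdot)$, and let $\zeta=0$ on $\overline{B_1'}$. Define
\[
u_0(x):=\int_{\zeta(x)}^\infty q(x,t)\,\omega(t)\,dt,\qquad\qquad \varphi_0(x'):=\int_0^\infty q\big((x',0),t\big)\,\omega(t)\,dt .
\]
Then $\varphi_0=A-B|x'|^2$ with $A,B>0$. We have $Lq=4\omega'/\omega$ and $|\nabla q|^2=4q_t$, and $\nabla\zeta=-\nabla q/q_t$ at $t=\zeta$. Outside $\overline{B_1'}$,
\begin{equation}\label{e:hertz}
D^2u_0=\int_\zeta^\infty D^2q\;\omega\,dt+\omega(\zeta)\,\frac{\nabla q\otimes\nabla q}{q_t}\Big|_{t=\zeta}.
\end{equation}
Consequently $Lu_0=-4\omega(\zeta)+4\omega(\zeta)=0$ there.

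Since $y^2\le\zeta$, the function $u_0$ is continuous and $|y|^a\de_yu_0$ is bounded. Also $\de_yu_0\le0$ for $y>0$, so $u_0$ is a supersolution, and $u_0\to0$ at infinity. On $\overline{B_1'}$ we have $u_0=\varphi_0$. For $y=0$ and $|x'|>1$ we have $\zeta=|x'|^2-1$ and
\[
u_0-\varphi_0=\int_0^\zeta\frac{\zeta-t}{1+t}\,\omega(t)\,dt,
\]
which is positive and comparable to $\zeta^{1+s}$ for small $\zeta$. Hence $u_0$ solves \eqref{e:pb} in $\R^{n+1}$, with contact set $\overline{B_1'}$ and only regular points. By \eqref{e:hertz}, $D^2u_0$ is negative definite on $(\nabla q)^\perp$. So $(\R^{n+1},\varphi_0)$ is good. After a dilation, $\{\varphi_0\ge0\}$ is as small a ball as we wish.

Finally, let $s=\frac12$ and let $\eps>0$ be small. Since $u_0$ is asymptotic to a multiple of $K$ together with all derivatives, $\Omega_0:=\{u_0>\eps\}$ is a dilation of a domain smoothly close to a ball. It satisfies (H1), and it contains any given bounded set once $\eps$ is small enough. The function $u_0-\eps$ solves \eqref{e:pb} for the data $(\Omega_0,\varphi_0-\eps)$, which are therefore good.

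\end{document}
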